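\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\bout}{\overline{CV_n}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Pet}{\mathrm{Pet}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ov}{\mathrm{ov}}

\begin{document}
\title[Connectivity of $\partial FF_n$]{Path Connectivity and Higher Connectivity of the Boundary of the Free Factor Complex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The Gromov boundary of the free factor complex of $F_n$ is path connected and locally path connected, and in fact linearly connected, for every $n\geq 3$. For each $k$, it is $k$-connected and locally $k$-connected once $n$ is large. The same holds for the set of points that are not of surface type.
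\end{abstract}
\maketitle

\section{Introduction}

Many of the hyperbolic graphs used to study groups are locally infinite. Their boundaries are not compact, and even basic topological questions about them can be difficult. The best understood example is the curve graph of a surface. Its boundary is the space of ending laminations \cite{Kla}. Gabai \cite{Gab09,Gab14} showed that this space is path connected and locally path connected except in the lowest complexity, and that its connectivity grows with the complexity of the surface.

For $\Out(F_n)$ the corresponding space is the boundary of the \emph{free factor complex} $FF_n$. The complex is hyperbolic \cite{BF14}, and its boundary is a quotient of the space of arational trees \cite{BR,Ham}. Bestvina, Chaika and Hensel \cite{BCH} proved that $\partial FF_n$ is path connected and locally path connected for $n\geq 18$. They asked whether it is path connected for all $n\geq3$, and whether higher connectivity holds in large rank. We answer both questions.

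\begin{thm}\label{thm:main}
For every $n\geq 3$ the boundary $\partial FF_n$ is path connected and locally path connected. More precisely, for each visual metric there is a constant $\Lambda$ such that any two distinct points $\xi,\xi'$ are joined by a path of diameter at most $\Lambda\, d(\xi,\xi')$, no interior point of which is of surface type.
\end{thm}

The range is optimal: in rank two the relevant complex is the Farey graph, whose boundary is totally disconnected. The diameter bound says that $\partial FF_n$ is linearly connected, which answers a question of Wright \cite[Question~1.8]{Wri}. The last clause shows that the points not of surface type form a path connected set, which answers a question of Horbez recorded in \cite{BCH}.

\begin{thm}\label{thm:higher}
For every $k\geq1$ there is $N(k)$ such that $\partial FF_n$ is $(k-1)$-connected and locally $(k-1)$-connected for all $n\geq N(k)$. More precisely, for each visual metric there is $\Lambda$ such that, for $1\leq j\leq k$, every nonconstant continuous map $h:S^{j-1}\to\partial FF_n$ extends to the $j$-disc with image of diameter at most $\Lambda\,\mathrm{diam}\,h(S^{j-1})$. The image of the open disc can be taken to contain no point of surface type.
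\end{thm}

Theorem~\ref{thm:main} also extends the coarse geometric applications of \cite{BCH} to all ranks.

\begin{cor}\label{cor:ends}
For $n\geq3$ the free factor complex, the free splitting complex, the cyclic splitting complex and the maximal cyclic splitting complex of $F_n$ are one-ended.
\end{cor}

\subsection{Outline of proof}
We list countably many open subsets of $\bout$, the \emph{test sets}, such that a boundary tree lying in all of them is free and arational. We start with a family of simplicial trees and repeatedly replace it by a nearby family inside the next test set. These families need not converge in $\bout$, but hyperbolicity makes them converge to a continuous family in $\partial FF_n$.

For paths, the trees are cyclic splittings dual to pairs of commuting Nielsen twists. High powers of two such twists pull other paths towards the segment between their dual trees. Membership in a test set is guaranteed by conditions on homology modulo $5$, and these conditions are invariant under fifth powers of twists. It therefore suffices to show that the twists satisfying them span a connected graph. This follows from Magnus's generating set for $IA_n$.

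In higher dimensions the trees are free splittings dual to loops at the basepoint of a graph. The Degree Theorem of Hatcher and Vogtmann provides many such loops in any family of small dimension. The main work is to deform the family so that a prescribed conjugacy class crosses many of them.

Section~\ref{sec:prelim} contains the background and the limiting argument. Section~\ref{sec:twists} treats paths and Section~\ref{sec:petals} treats higher dimensional families. The two theorems are proved in Section~\ref{sec:proof} and the corollary in Section~\ref{sec:ends}. Theorem~\ref{thm:main} does not depend on Section~\ref{sec:petals}.

\subsection{Previous work}
As far as we know, the bound $n\geq18$ of \cite{BCH} was the best available; it is the one quoted in the recent paper \cite{Mu}. The strategy of avoiding countably many closed sets one at a time comes from \cite{Gab09,BCH}. Using powers of an automorphism to make detours small appears in \cite{LS,CH,BCH,Wri}. The paths of \cite{BCH} are assembled from spaces of laminations on surfaces, and the rank is needed to pass from one surface to another. Our constructions use no surfaces.

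Mann and Reynolds \cite{MR}, adapting an idea of Gabai, used compatible cyclic splittings to construct individual arational trees. Lemma~\ref{lem:dynamics} is a version of the twist computation of Cohen and Lustig \cite{CL}. The criterion in Lemma~\ref{lem:test} rests on the transversality of translates of the subtree of a reducing factor, as in Reynolds \cite{Rey}. Lemma~\ref{lem:splittings} uses Putman's method \cite{Put} for proving connectivity, and the filling argument in Section~\ref{sec:proof} is modelled on Bestvina and Mess \cite{BM}.

\subsection{Questions}
\begin{enumerate}
\item Our $N(k)$ is effective but very large. What is its optimal value? The group $\Out(F_n)$ is $(2n-5)$-connected at infinity \cite{BF00}. Is $\partial FF_n$ also $(2n-5)$-connected?
\item Is the set of arational trees in $\partial CV_n$ path connected? This question from \cite{BCH} is not settled here.
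\end{enumerate}

\section{$\Out(F_n)$ preliminaries}\label{sec:prelim}

Throughout, $n\geq3$ and $F=F_n$. The letter $C$ denotes a constant that depends only on $n$ and $k$ and may change from line to line.

\subsection{Outer space and arational trees}
Let $cv_n$ be unprojectivized Outer space, and let $\overline{cv_n}$ be its closure, the space of nontrivial minimal very small $F$-trees. We identify a tree $T$ with its translation length function $\ell_T$. The resulting topology agrees with the equivariant Gromov--Hausdorff topology \cite{Pau}. Automorphisms act on the right, by $\ell_{T\phi}(g)=\ell_T(\phi(g))$. The projectivization $\bout=CV_n\cup\partial CV_n$ is compact and metrizable, and $\partial CV_n$ is closed in it. When a scale is needed, we normalize the sum of the translation lengths of all words of length at most two to be $1$.

In a very small tree, two hyperbolic elements whose axes share an end commute. Otherwise they generate a free group of rank two, and two non-commuting elements of its commutator subgroup fix a common ray.

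We regard a primitive element as a vertex of $FF_n$. Let $\pi:CV_n\to FF_n$ send a graph to a factor carried by a proper subgraph. Fix a primitive basepoint $o\in FF_n$, and write $(\cdot|\cdot)$ for the Gromov product at $o$, extended to the boundary. A visual metric is bi-Lipschitz to $e^{-\epsilon(\cdot|\cdot)}$ for some $\epsilon>0$.

A tree in $\partial CV_n$ is \emph{arational} if no nontrivial proper free factor acts with dense orbits on an invariant subtree, where the subtree may be a point. We use the following results.

\begin{thm}\label{thm:known}\mbox{}
\begin{enumerate}
\item \cite{BF14} The complex $FF_n$ is hyperbolic, and $\pi$ takes geodesics of the Lipschitz metric to reparametrized quasigeodesics with uniform constants.
\item \cite[Corollary~5.3]{BR} The primitive elements that are elliptic in a given tree form a subset of $FF_n$ of diameter at most $C$.
\item \cite[Sections~7 and~8]{BR} There is a surjection $\Phi$ from the arational trees to $\partial FF_n$ with the following properties. If $Y_i\in CV_n$ converge to an arational tree $T$, then $\pi(Y_i)\to\Phi(T)$. If $T_i\in\partial CV_n$ converge to $T$, and $b_i$ is primitive and elliptic in $T_i$, then $b_i\to\Phi(T)$.
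\item \cite{Rey,BR} An arational tree $T$ is either free or dual to a lamination on a compact surface with one boundary component. Which case occurs depends only on $\Phi(T)$.
\end{enumerate}
\end{thm}

In the second case of (4), $\Phi(T)$ is said to be of \emph{surface type}.

\subsection{Test sets}
For $a,g\in F$ put
\[ \ov_T(a,g)=\ell_T(a)-\tfrac12\min\{\ell_T(agag^{-1}),\ \ell_T(aga^{-1}g^{-1})\}. \]
By the standard formulas for the length of a product \cite{CM,Pau}, this number is positive exactly when $a$ is hyperbolic and the axes of $a$ and $gag^{-1}$ share a nondegenerate arc. In that case it is at most the length of their intersection. For a homomorphism $\theta:F\to\Z$, define the open sets
\begin{align*}
O_a&=\{T\in\bout:\ell_T(a)>0\},\\
O_{a,\theta}&=\{T\in\bout:\ov_T(a,g)>0\text{ for some $g$ with }\theta(g)\neq0\}\subset O_a .
\end{align*}
Write $H=H_1(F;\Z/5)$.

\begin{defin}
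The \emph{test sets} are the following countably many sets:
\begin{enumerate}
\item[(A)] $O_{a,\theta}$, where $[a]\neq0$ in $H$, $\theta$ is surjective, and $\theta(a)=0$;
\item[(B)] for even $n$, the sets $O_a$ where $a=\prod[x_i,y_i]$ for some basis $\{x_i,y_i\}$.
\end{enumerate}
\end{defin}

\begin{lem}\label{lem:test}
A tree $T\in\partial CV_n$ that lies in every test set is arational and free.
\end{lem}

\begin{proof}
Let $A$ be a nontrivial proper free factor and let $g\notin A$. For $Y\in cv_n$, let $Y_A$ be the minimal $A$-subtree and put $J=Y_A\cap gY_A$. We first show that
\begin{equation}\label{eq:overlap}
\mathrm{length}(J)\leq\vol(Y_A/A).
\end{equation}
The free group $\langle A,g\rangle$ has $A$ as a proper free factor, so comparing ranks shows that it equals $A*\langle g\rangle$. Hence the graph with vertex set $F/A$, and an edge from $hA$ to $hgA$ for each $h\in F$, is a forest. Given $y\in Y$, every edge $h$ with $y\in hJ$ has both endpoints in the finite set $\{hA:y\in hY_A\}$. Therefore
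\[ \#\{h:y\in hJ\}\leq\#\{hA:y\in hY_A\}. \]
Integrating over $Y/F$ gives \eqref{eq:overlap}.

Suppose now that $A$ acts with dense orbits on a subtree of $T$. Choose a primitive $a\in A$ and a surjective $\theta$ that vanishes on $A$. Since $T\in O_{a,\theta}$, the subtree is nondegenerate, and $\ov_T(a,g)>0$ for some $g\notin A$. Take $Y^i\in cv_n$ converging to $T$. By \eqref{eq:overlap}, the volumes of $Y^i_A/A$ stay bounded away from zero.

On the other hand, for every $\epsilon>0$ there is a free simplicial $A$-tree of covolume less than $\epsilon$ with an equivariant $1$-Lipschitz map to $T$ \cite[Proposition~2.2]{LL}. The best Lipschitz constant of a map from this tree is a maximum of finitely many ratios of translation lengths \cite{FM}. So for large $i$ it has a $2$-Lipschitz map to $Y_A^i$, which is onto by minimality. Thus $\vol(Y^i_A/A)\leq2\epsilon$, a contradiction. Hence $T$ is arational.

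If $T$ were not free, the boundary word of a surface would be elliptic in $T$. In a suitable basis this word is $\prod[x_i,y_i]$ or $\prod x_i^2$. These are excluded by (B) and (A) respectively.
\end{proof}

\subsection{Folding paths}
We recall Skora's deformation. Let $X=\{x_1,\dots,x_n\}$ be a basis, and let $\Omega_X\subset\overline{cv_n}$ be the open set of trees in which every $x_i$ is hyperbolic. For $T\in\Omega_X$, let $y$ be the centre of the tripod with ends $x_1^{-\infty},x_1^{+\infty},x_2^{+\infty}$. It is also the centre of $x_1^{-m}z,x_1^mz,x_2^mz$ for any fixed $z\in T$ and large $m$. This description persists in nearby trees, so $y$ varies continuously with $T$.

Let $T_0$ be the Cayley tree of $X$ with edge lengths $d(y,x_iy)$, and map it to $T$ by sending the base vertex to $y$. This morphism depends continuously on $T$. It is isometric on each edge and on the axis of $x_1$. Folding it at unit speed gives trees $T_t$ for $t\in[0,\infty]$, with $T_\infty=T$ and with $1$-Lipschitz maps $T_t\to T_{t'}$ for $t\leq t'$. By \cite[Section~3]{GL}, the tree $T_t$ is minimal, depends continuously on $(T,t)$, and is simplicial when $T$ is. If $T\in cv_n$, the path stays in $cv_n$. It is then a Lipschitz geodesic up to parametrization, since the length of $x_1$ is constant.

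\begin{lem}\label{lem:cone}
For every rose $R\in CV_n$ there is a contraction of $CV_n$ to $R$ such that the track of each point $Y$ projects into the $C$-neighbourhood of a geodesic from $\pi(Y)$ to $\pi(R)$.
\end{lem}

\begin{proof}
Use the basis given by $R$. Run $Y_t$ backwards, and then move linearly to $R$ inside its simplex. Theorem~\ref{thm:known}(1) gives the estimate.
\end{proof}

\begin{lem}\label{lem:shadow}
Let $T\in\partial CV_n$ be simplicial, and let $b$ be a primitive element that is elliptic in $T$. Then $T$ has a neighbourhood $U\subset\bout$ such that every arational $T'\in U$ satisfies
\[ (\Phi(T')\,|\,b)\geq d(o,b)-C. \]
\end{lem}

\begin{proof}
Choose a basis $X$ containing $o$. If $T\notin\Omega_X$, then $d(o,b)\leq C$ by Theorem~\ref{thm:known}(2), and there is nothing to prove.

Otherwise consider the path $T_t$. The set of times at which it lies in $cv_n$ is open, so there is a first time $t_1>0$ at which it does not. The tree $T_{t_1}$ is simplicial and not free, so the systole of $T_t/F$ tends to zero as $t\uparrow t_1$. Fix $t<t_1$ such that an embedded loop of $T_t/F$ is shorter than every edge of $T$. This loop represents a primitive element that is elliptic in $T$. Hence $d(\pi(T_t),b)\leq C$.

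By continuity, $d(\pi(Y_t),b)\leq C$ for all $Y\in CV_n$ in some open neighbourhood $U$ of $T$. Theorem~\ref{thm:known}(1) then gives $(\pi(Y)|b)\geq d(o,b)-C$. Now let $Y$ tend to $T'$.
\end{proof}

\subsection{Systems of trees}

\begin{defin}
A \emph{system} on $\R^k$ is a cover of $\R^k$ by sets $V$, together with nonempty compact sets $K_V\subset\partial CV_n$ of simplicial trees, such that for each $x\in\R^k$:
\begin{enumerate}
\item only finitely many $V$ contain $x$, and their union is a neighbourhood of $x$;
\item some primitive element $b(x)$ is elliptic in every tree of $\bigcup_{V\ni x}K_V$.
\end{enumerate}
A class of systems is \emph{refinable} if the following holds. Given a system $(V,K_V)$ in the class, open sets $U_V\supset K_V$, and a test set $O$, the class contains a system $(V',K_{V'})$ in which each $V'$ has a \emph{parent} $V$ with
\[ V'\subset V,\qquad K_{V'}\subset U_V\cap O. \]
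\end{defin}

By Theorem~\ref{thm:known}(2), $d(b(x),b(x'))\leq C$ whenever $x$ and $x'$ lie in a common member of the cover.

\begin{prop}\label{prop:limit}
For every system in a refinable class there is a continuous map $f:\R^k\to\partial FF_n$ that takes no value of surface type and satisfies
\[ (f(x)\,|\,b(x))\geq d(o,b(x))-C\qquad\text{for all }x. \]
\end{prop}

\begin{proof}
List the test sets as $O_1,O_2,\dots$, and call the given system level $0$. We construct systems of all levels $i\geq1$, with primitive elements $b_i(x)$, together with open sets $U_V\supset K_V$ at every level. Level $i$ is obtained by refining level $i-1$ with respect to its sets $U_V$ and the test set $O_i$. For $V$ of level $i\geq1$, we choose $U_V$ with closure contained in $O_i$ and in the open set of the parent of $V$. By Lemma~\ref{lem:shadow} we may also require, at every level $i\geq0$, that
\begin{equation}\label{eq:shadow}
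(\Phi(T)\,|\,b_i(x))\geq d(o,b_i(x))-C\qquad\text{for $x\in V$ and arational $T\in U_V$.}
\end{equation}

Fix $x$. By K\"onig's lemma there are members $V_0,V_1,\dots$ containing $x$, each the parent of the next. Choose $T_i\in K_{V_i}$ and an accumulation point $T_x$ of this sequence. Then $T_x\in\partial CV_n$ lies in every $U_{V_i}$, so it is free and arational by Lemma~\ref{lem:test}. Put $f(x)=\Phi(T_x)$. The inequality \eqref{eq:shadow} holds for $T_x$ at every level, and level $0$ gives the stated estimate.

For fixed $i$, every $x'$ close to $x$ shares a member of level $i$ with $x$. Hence $(f(x)|f(x'))\geq d(o,b_i(x))-C$. By Theorem~\ref{thm:known}(3), the right side is unbounded in $i$. So $f$ is continuous at $x$.
\end{proof}

\section{Twists, Bridges and Good Twists}\label{sec:twists}

In this section we construct a refinable class of systems on $\R$ for every $n\geq3$.

\subsection{Twists and bridges}
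A decomposition $F=B*\langle s\rangle$ determines a one-edge nonseparating free splitting $S$ with vertex group $B$. It also determines a homomorphism $\eta_S:F\to\Z$, the exponent sum of $s$, which depends only on $S$ up to sign. The length $\ell_S(g)$ is the number of letters $s^{\pm1}$ in the cyclically reduced form of $g$. If $X$ is a basis, $s\in X$ and $B=\langle X\setminus s\rangle$, we write $S=S(X,s)$.

For a primitive element $c$ of $B$, let $\tau$ be the outer automorphism that fixes $B$ and sends $s$ to $sc$. We call $\tau$ a \emph{twist on $S$} with \emph{twisting element} $c$. Replacing $s$ by $s^{-1}$ shows that $s\mapsto cs$ is also a twist on $S$. Every stable letter for $S$ lies in $Bs^{\pm1}B$, so these right and left twists are all the twists on $S$.

Let $Z_\tau$ be the Bass--Serre tree of the HNN extension with vertex group $B*\langle scs^{-1}\rangle$, edge group $\langle c\rangle$ and stable letter $s$. By Britton's lemma, $\ell_{Z_\tau}(g)$ counts the letters $s^{\pm1}$ of the cyclic word $g$ that do not belong to a subword $sc^ms^{-1}$. In particular
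\begin{equation}\label{eq:hom}
\ell_{Z_\tau}(g)\geq|\eta_S(g)| .
\end{equation}

\begin{defin}
A \emph{bridge} is a pair of twists $\tau,\tau'$ of one of the following forms.
\begin{enumerate}
\item[(I)] There is a basis with distinct letters $s,s',c$ such that $\tau:s\mapsto sc$ and $\tau':s'\mapsto s'c'$, where $c'=c^{-1}$ and all other letters are fixed.
\item[(II)] We have $F=B*\langle s\rangle$, $\tau:s\mapsto sc$ and $\tau':s\mapsto c's$, where $c,c'$ are primitive in $B$ and $c'$ is not conjugate to $c^{\pm1}$.
\end{enumerate}
Let $\mathcal T$ be the graph whose vertices are the twists and whose edges are the bridges.
\end{defin}

The two twists of a bridge commute, and $Z_\tau,Z_{\tau'}$ have a common refinement with two edges. In type (I) it has the single vertex group generated by $scs^{-1}$, $s'cs'^{-1}$ and the letters other than $s,s'$. In type (II) it has the two vertex groups $B$ and $\langle scs^{-1},c'\rangle$. Hence the convex combinations of $\ell_{Z_\tau}$ and $\ell_{Z_{\tau'}}$ are simplicial trees whose edge groups are conjugate to $\langle c\rangle$ or $\langle c'\rangle$. Both $c$ and $c'$ are elliptic in all of them. We call this compact set of trees the \emph{segment} of the bridge.

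\begin{lem}\label{lem:dynamics}
Let $\tau,\tau'$ be a bridge, and suppose that $c$ and $c'$ are hyperbolic in $T\in\overline{cv_n}$. For each $g\in F$ and all $i,j\geq0$,
\[ \ell_T(\tau^i\tau'^j(g))=i\,\ell_T(c)\,\ell_{Z_\tau}(g)+j\,\ell_T(c')\,\ell_{Z_{\tau'}}(g)+O(1), \]
where the error is bounded independently of $i$ and $j$.
\end{lem}

\begin{proof}
Suppose that $g_1,\dots,g_r$ are hyperbolic and that $g_m$ does not commute with $h_mg_{m+1}h_m^{-1}$, with indices taken modulo $r$. The axes of these two elements have bounded intersection, so the cancellation at each junction of the cyclic product $\prod g_m^{e_m}h_m$ is bounded. Once all $|e_m|$ are large, its translation length is therefore $\sum|e_m|\ell_T(g_m)+O(1)$.

The word $\tau^i\tau'^j(g)$ arises from the cyclically reduced word $g$ by inserting blocks $c^{\pm i}$ and $c'^{\pm j}$. In type (I), the two blocks in a subword $sc^ms^{-1}$ or $s'c^ms'^{-1}$ cancel. The two blocks in $sc^ms'^{-1}$ or $s'c^ms^{-1}$ combine to $c^{\pm(i+j)}$. In type (II), the two blocks in $sc^ms^{-1}$ or $s^{-1}c'^ms$ cancel.

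After these simplifications, two consecutive blocks that are powers of the same element are separated by a subword of $g$ that is not such a power. In type (II), no conjugate of $c$ commutes with a conjugate of $c'$. So the first paragraph applies and proves the formula when $i$ and $j$ are both large. The same argument proves it when $i=0$ or $j=0$.

For each of the finitely many remaining values of $j$, apply the case $j=0$ to $\tau'^j(g)$, and use that $\tau'$ preserves $Z_\tau$. The remaining values of $i$ are handled symmetrically.
\end{proof}

Taking $T\in cv_n$ shows that segments lie in $\partial CV_n$. It also shows that $\tau$ determines $Z_\tau$, and hence determines $c$ up to conjugacy and inversion. The action of $\tau$ on homology determines $\pm\eta_S$. The group $\Out(F)$ acts on $\mathcal T$ by $\tau\cdot\phi=\phi^{-1}\tau\phi$, and $Z_{\tau\cdot\phi}=Z_\tau\phi$.

\subsection{Good twists}
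Fix a test set $O$. In case (B), let $\omega=\sum[x_i]\wedge[y_i]\in\bigwedge^2H$. This nondegenerate form is the reduction modulo $5$ of the class of $a$ in $[F,F]/[F,[F,F]]$.

\begin{defin}
A twist on $S$ with twisting element $c$ is \emph{good} if
\begin{itemize}
\item in case (A), both $\eta_S(a)$ and $\theta(c)$ are nonzero modulo $5$;
\item in case (B), $[c]\in H$ is not a multiple of the contraction $\iota_{\eta_S}\omega$.
\end{itemize}
\end{defin}

\begin{lem}\label{lem:good}
The segment of a bridge between two good twists lies in $O$.
\end{lem}

\begin{proof}
In case (A), the element $a$ is hyperbolic in each tree of the segment by \eqref{eq:hom}. An edge of its axis is fixed by a conjugate $g$ of $c$ or $c'$, and $\theta(g)\neq0$. This edge also lies on the axis of $gag^{-1}$.

In case (B), a twist $\tau$ changes $\omega$ by $\pm[c]\wedge\iota_{\eta_S}\omega$. So a good twist does not fix the conjugacy class of $a$. Since $\tau$ fixes the vertex group of $Z_\tau$ pointwise, $a$ is hyperbolic in $Z_\tau$. This holds at both ends of the segment, and hence along it.
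\end{proof}

Let $\mathcal S$ be the graph of one-edge nonseparating free splittings, in which $S(X,s)$ is joined to $S(X,s')$ for distinct letters $s,s'$ of any basis $X$. Let $W\subset H\setminus\{0\}$. Call $\eta\in H^1(F;\Z)$ \emph{generic} if $\eta(w)\neq0$ in $\Z/5$ for all $w\in W$. Let $\mathcal S_W$ be the full subgraph on the splittings $S$ with $\eta_S$ generic.

\begin{lem}\label{lem:splittings}
If $|W|\leq4$, then $\mathcal S_W$ is nonempty and connected.
\end{lem}

\begin{proof}
Four hyperplanes do not cover $(\Z/5)^n$, and each nonzero vector lifts to a primitive integral vector. So $\mathcal S_W$ is nonempty. Note also that if $\eta$ is generic and $\eta'$ is arbitrary, then $\eta'+j\eta$ is generic for some $j$, because each $w\in W$ excludes only one residue.

The stabilizer of a splitting $S$ contains $\mathrm{Aut}(B)$ and the maps $s\mapsto s^{\pm1}b$ with $b\in B$. It therefore surjects onto the stabilizer of $\pm\eta_S$ in $GL_n(\Z)$. This has two consequences:
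\begin{enumerate}
\item[(i)] the kernel $IA_n$ of $\mathrm{Aut}(F)\to GL_n(\Z)$ is transitive on the splittings with a given $\pm\eta_S$;
\item[(ii)] every basis of $H^1(F;\Z)$ that contains $\eta_S$ is dual to a basis $X$ of $F$ with $S=S(X,s)$ for some $s\in X$.
\end{enumerate}

Let $S\in\mathcal S_W$. By (ii) we can write $S=S(X,s)$ with $S(X,x)\in\mathcal S_W$ for all $x\in X$. The group $IA_n$ acts on $\mathcal S_W$. By Magnus \cite{Mag}, it is generated by the automorphisms $x\mapsto yxy^{-1}$ and $x\mapsto x[y,z]$, for distinct letters $x,y,z\in X$. Such a generator fixes $S(X,x)$, which is equal or adjacent to $S$. Hence $IA_n$ preserves the component of $S$.

Now let $S,S'\in\mathcal S_W$. The classes $\eta_S,\eta_{S'}$ lie in a rank two summand of $H^1(F;\Z)$. Since $n\geq3$, some $\eta$ is primitive modulo this summand. Adding a multiple of $\eta_S$ makes $\eta$ generic. By (ii), both $S$ and $S'$ have a neighbour with class $\pm\eta$. By (i), these two neighbours lie in the same component.
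\end{proof}

Let $\mathcal T_W\subset\mathcal T$ be the full subgraph on the good twists on splittings in $\mathcal S_W$. It is invariant under every automorphism that acts trivially on $H$.

\begin{prop}\label{prop:connected}
If $|W|\leq3$, then $\mathcal T_W$ is connected and contains an edge. The whole graph $\mathcal T$ is also connected.
\end{prop}

\begin{proof}
In case (A), add $[a]$ to $W$; this does not change $\mathcal T_W$. Lemma~\ref{lem:splittings} still applies. For $S\in\mathcal S_W$, the class $\theta$ is not a multiple of $\eta_S$ modulo $5$, since $\theta(a)=0$ and $\theta$ is surjective.

In both cases, therefore, a twist on $S\in\mathcal S_W$ is good exactly when $[c]$ avoids a certain proper subspace of $H_1(B;\Z/5)$. This space has dimension at least two, so at least five lines are not contained in that subspace. Each line contains the class of a primitive element of $B$. A right twist and a left twist whose twisting elements span different lines form a bridge of type (II). So the good twists on $S$ span a connected graph with at least one edge.

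It remains to connect the good twists on adjacent vertices $S=S(X,s)$ and $S'=S(X,s')$ of $\mathcal S_W$. Let $E=\langle X\setminus\{s,s'\}\rangle$. A primitive element of $E$ that is good for both splittings gives a bridge of type (I). In case (B) such an element exists, since $E$ has rank at least two and only two lines are excluded. In case (A) it exists unless $\theta$ lies in the span of $\eta_S,\eta_{S'}$ modulo $5$.

In this last situation choose a letter $x\in E$, and let $X'$ be obtained from $X$ by replacing $s$ with $sx^j$. The splitting $S''=S(X',x)$ is adjacent to both $S$ and $S'$, and it lies in $\mathcal S_W$ for a suitable $j$. The classes $\eta_S,\eta_{S'},\eta_{S''}$ are independent modulo $5$, and $\theta$ is a combination of the first two with both coefficients nonzero. So $\theta$ lies neither in the span of $\eta_S,\eta_{S''}$ nor in that of $\eta_{S'},\eta_{S''}$, and we can pass through $S''$.

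The same argument, with $W=\emptyset$ and no goodness condition, shows that $\mathcal T$ is connected.
\end{proof}

\subsection{Twist lines}
Let $(\tau_m)_{m\in\Z}$ be an edge path in $\mathcal T$, with twisting elements $c_m$. Divide $\R$ into consecutive nondegenerate compact intervals $V_m$, and let $K_{V_m}$ be the segment of the bridge $\tau_m,\tau_{m+1}$. This is a system, because $c_m$ is elliptic along both segments that contain $Z_{\tau_m}$. We call it a \emph{twist line}.

\begin{thm}\label{thm:lines}
For every $n\geq3$, the twist lines form a refinable class.
\end{thm}

\begin{proof}
Let open sets $U_m\supset K_{V_m}$ and a test set $O$ be given. Put $\phi_m=\tau_m^5$ and $\mathcal T_m=\mathcal T_{\{[c_m],[c_{m+1}]\}}$. Every $\phi_l$ acts trivially on $H$, and so preserves $\mathcal T_m$. By Proposition~\ref{prop:connected} we can choose a vertex $\rho_m\in\mathcal T_{m-1}\cap\mathcal T_m$ for each $m$. We can then choose a finite connected subgraph $\Gamma_m\subset\mathcal T_m$, with at least one edge, that contains
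\[ \rho_m,\qquad\rho_{m+1},\qquad\rho_m\cdot\phi_m,\qquad\rho_m\cdot\phi_{m+1}. \]
Write $\Gamma_m(i,j)=\Gamma_m\cdot\phi_m^i\phi_{m+1}^j$. These graphs lie in $\mathcal T_m$, so their segments lie in $O$ by Lemma~\ref{lem:good}. Since $\phi_m$ and $\phi_{m+1}$ commute, $\Gamma_m(i,j)$ meets both $\Gamma_m(i+1,j)$ and $\Gamma_m(i,j+1)$.

By \eqref{eq:hom}, the elements $c_m$ and $c_{m+1}$ are hyperbolic in $Z_\rho$ for each of the finitely many vertices $\rho$ of $\Gamma_m$. Apply Lemma~\ref{lem:dynamics} to these trees and take convex combinations. It follows that, as $i+j\to\infty$ with $i,j\geq0$, the segments of $\Gamma_m(i,j)$ accumulate only on $K_{V_m}$. So they lie in $U_m$ once $i+j\geq L_m$, say.

Choose $N_m\geq\max(L_{m-1},L_m)$. Take the union of the graphs $\Gamma_m(i,j)$ along the lattice path from $(N_m,0)$ to $(N_m,N_{m+1})$ to $(0,N_{m+1})$. This union is connected, and its segments lie in $U_m\cap O$. It contains an edge path of positive length from $\rho_m\cdot\phi_m^{N_m}$ to $\rho_{m+1}\cdot\phi_{m+1}^{N_{m+1}}$. Subdivide $V_m$ according to this path. The paths for consecutive $m$ fit together to give the required twist line.
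\end{proof}

\section{Families of higher dimension}\label{sec:petals}

Fix $k\geq1$. We now construct a refinable class of systems on $\R^k$ when $n$ is large in terms of $k$.

\subsection{Petals}
For a free group $E$, let $\A(E)$ be its Auter space. This is the space of finite metric graphs $G$ without separating edges, equipped with a basepoint $*$ and an identification $\pi_1(G,*)=E$. We do not normalize the volume. The vertices of $G$ are $*$ and the points of valence at least three. The \emph{degree} of $G$ is $\sum_{v\neq *}(\mathrm{valence}(v)-2)$.

\begin{thm}[Degree Theorem \cite{HV}]
The subspace $\A_k(E)\subset\A(E)$ of graphs of degree at most $k$ is $(k-1)$-connected.
\end{thm}

A \emph{petal} is a pair $\mathbf t=(\langle t\rangle,B)$ with $F=B*\langle t\rangle$ and $t\neq1$. We write $S(\mathbf t)$ for the associated free splitting. A set $\Sigma$ of petals is \emph{compatible} if there is a basis $X$ such that each of them has the form $(\langle t\rangle,\langle X\setminus t\rangle)$ with $t\in X$. Its \emph{complement} $E_\Sigma$ is the intersection of the groups $B$, so that $F=E_\Sigma*\langle\Sigma\rangle$.

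The loop edges at the basepoint of $G\in\A(F)$ define a compatible set $\Pet(G)$. We have $\Sigma\subset\Pet(G)$ exactly when $G$ is the wedge of a graph in $\A(E_\Sigma)$ and a rose on $\Sigma$. A graph of degree at most $k$ has at most $k+1$ vertices, and at most $3k$ of its edges meet a vertex other than $*$. It therefore has at least $n-3k$ petals.

\subsection{Thin covers}
Two members of a cover are \emph{within $m$ steps} of each other if they are at distance at most $m$ in its nerve.

\begin{lem}\label{lem:cover}
There is $L=L(k)$ with the following property. Given an open cover $\mathcal W$ of $\R^k$ and $m\geq1$, there is a locally finite cover by open balls, each meeting at most $L$ of the balls, itself included, such that all balls within $m$ steps of any one ball lie in a single member of $\mathcal W$.
\end{lem}

\begin{proof}
Let $\rho(x)$ be the supremum of the radii at most $1$ for which the ball about $x$ lies in a member of $\mathcal W$. This function is positive and $1$-Lipschitz. Take a maximal disjoint family of balls $B\bigl(x,\rho(x)/(100(m+1))\bigr)$ and triple their radii. The new balls cover $\R^k$. Those within $m$ steps of the one centred at $x$ lie in $B(x,\rho(x)/2)$. Two of them that meet have comparable radii, so comparing volumes gives $L$.
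\end{proof}

Call a cover \emph{thin} if it is locally finite, consists of bounded open sets, and each member meets at most $L$ members.

Let $x\mapsto G_x\in\A(F)$ be continuous. Each point $z$ has a neighbourhood $N_z$ over which $G_x$ collapses onto $G_z$ along a forest, up to changing the metric. Then $\Pet(G_x)\subset\Pet(G_z)$ for $x\in N_z$. A thin cover is \emph{fine for $G$} if each member, together with all members meeting it, lies in one $N_z$. Such covers exist by Lemma~\ref{lem:cover}. For a fine cover and any choice of points $x_V\in V$, the set $\bigcup_{V\ni x}\Pet(G_{x_V})$ is compatible for each $x$.

Conversely, compatible petals can be realized by a family of graphs.

\begin{lem}\label{lem:realize}
Suppose that each member $V$ of a thin cover carries a set $\Sigma_V$ of petals, and that $\bigcup_{V\ni x}\Sigma_V$ is compatible for each $x$. Then there are compact sets $Q_V\subset V$ whose interiors cover $\R^k$, and a continuous family $G_x\in\A_k(F)$, such that $\Sigma_V\subset\Pet(G_x)$ for $x\in Q_V$.
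\end{lem}

\begin{proof}
Choose the $Q_V$ to be subcomplexes of a triangulation of $\R^k$. For a simplex $\sigma$, let $\Sigma(\sigma)$ be the union of the $\Sigma_V$ with $\sigma\subset Q_V$. The graphs of degree at most $k$ whose petals include $\Sigma(\sigma)$ form a copy of $\A_k(E_{\Sigma(\sigma)})\times(0,\infty)^{\Sigma(\sigma)}$. This space is $(k-1)$-connected, and it contains the corresponding space for each face of $\sigma$. Define $G$ by induction on skeleta, mapping each simplex into its own space.
\end{proof}

\subsection{Petal systems}

\begin{defin}
A \emph{petal system} is a thin cover together with a set $M_V$ of $L+1$ petals for each member $V$, such that for each $x$ the sets $M_V$ with $x\in V$ are pairwise disjoint and have compatible union.
\end{defin}

We put $K_V=\{S(\mathbf t):\mathbf t\in M_V\}$. If $n>L(L+1)$, this is a system: take $b(x)$ in the complement of $\bigcup_{V\ni x}M_V$.

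\begin{thm}\label{thm:petals}
If $n$ is large enough in terms of $k$, the petal systems on $\R^k$ form a refinable class.
\end{thm}

The main ingredient is the following proposition, which we prove in the next subsection. Fix either an element $a\neq1$ of $F$ or a nonzero homomorphism $\theta:F\to\Z$. In the first case, call a petal $\mathbf t$ \emph{useful} if $a$ is hyperbolic in $S(\mathbf t)$. For a petal of a graph, this means that the immersed loop of $a$ crosses it. In the second case, call $\mathbf t$ useful if $\theta(t)\neq0$.

\begin{prop}\label{prop:useful}
Let $r\geq1$, let $n$ be large in terms of $k$ and $r$, and let $(V,M_V)$ be a petal system. There are compact sets $Q_V\subset V$ and a continuous family $G_x\in\A(F)$ such that for each $x\in\R^k$:
\begin{enumerate}
\item $G_x$ has at least $r$ useful petals;
\item for some $V$ with $x\in Q_V$, at least $L$ elements of $M_V$ are petals of $G_x$.
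\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:petals} assuming Proposition~\ref{prop:useful}]
Let $(V,M_V)$ and open sets $U_V\supset K_V$ be given. We first describe a construction that works for either notion of usefulness.

Apply the proposition with $r=L(L+2)$. Choose a cover $\{P\}$ that is fine for $G$, such that any $P$ meeting $Q_V$ lies in $V$. Pick $x_P\in P$, and let the parent of $P$ be a member $V$ as in (2) for the point $x_P$. Going through the cover one member at a time, choose a \emph{donor} $\mathbf s\in M_V\cap\Pet(G_{x_P})$ for each $P$, so that distinct members that meet have distinct donors. Then choose, in the same way, $L+1$ useful \emph{receivers} $\mathbf t_0,\dots,\mathbf t_L\in\Pet(G_{x_P})$. We require them to differ from the donors of all members meeting $P$ and from the receivers of the other members meeting $P$. The value of $r$ permits this.

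For an integer $N=N_P$ put
\[ u_N=\prod_{j=1}^N t_0^jt_1^j\cdots t_L^j . \]
Let $\phi_P$ be the automorphism that sends $s$ to $u_Ns$ and fixes the complement of $\mathbf s$. Define $M_P=\{\phi_P^{-1}(\mathbf t_i):0\leq i\leq L\}$. The corresponding trees are $S(\mathbf t_i)\phi_P$.

For each $x$, the donors and receivers of all $P\ni x$ are distinct letters of one basis. Hence these $\phi_P$ commute, and each fixes the receivers of the others as petals. Their product carries the sets $M_P$, for $P\ni x$, to the corresponding sets of receivers. So $(P,M_P)$ is a petal system, whatever the numbers $N_P$ are.

The words $u_N$ are prefixes of an infinite word that is not eventually periodic. Thus for fixed $h\neq1$ the cancellation in $u_N^{-1}hu_N$ is bounded independently of $N$. Counting the letters $t_i^{\pm1}$ in $\phi_P(g)$ gives
\begin{equation}\label{eq:count}
\ell_{S(\mathbf t_i)\phi_P}(g)=\tfrac12N(N+1)\,\ell_{S(\mathbf s)}(g)+O(1)
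\end{equation}
for each $g$. So the new trees converge projectively to $S(\mathbf s)\in K_V$, and $K_P\subset U_V$ for large $N$.

Now let $O=O_a$ or $O=O_{a,\theta}$ be a test set. Run the construction with usefulness defined by $a$. If $a$ is hyperbolic in $S(\mathbf s)$, then $K_P\subset O_a$ for large $N$ by \eqref{eq:count}. Otherwise $\phi_P$ fixes the conjugacy class of $a$, and $K_P\subset O_a$ because the receivers are useful. This settles the case $O=O_a$.

For $O=O_{a,\theta}$, run the construction a second time on the system just obtained, with the same open sets and with usefulness defined by $\theta$. Now $a$ is hyperbolic in the splitting of every donor. So for large $N$ the cyclically reduced word $\phi_P(a)$ contains $t_i^{\pm2}$ for each $i$. The axis of $a$ in $S(\mathbf t_i)\phi_P$ therefore contains two edges $e$ and $ge$, where $g$ is conjugate to $t_i$. Since $\theta(t_i)\neq0$, this tree lies in $O_{a,\theta}$.
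\end{proof}

\subsection{Producing useful petals: Proof of Proposition~\ref{prop:useful}}
We use spare petals to create useful ones. The local move is described first.

\begin{lem}\label{lem:move}
Let $\Pi$ be a compatible set with complement $E$, and let $W\subset\Pi$ consist of $R\geq2$ petals, none of them useful. Assume that $a$ is not conjugate into $\langle\Pi\rangle$, respectively that $\theta|_E\neq0$. Then each graph $G$ with $\Pi\subset\Pet(G)$ is the starting point of a path $G^\lambda\in\A(F)$, $\lambda\in[0,1]$, depending continuously on $G$, with the following properties. Let $\nu$ be the number of vertices of $G$.
\begin{enumerate}
\item $\Pi\setminus W\subset\Pet(G^\lambda)$, and $G^\lambda$ has at most $\nu+R$ vertices.
\item $G^\lambda$ has at most two fewer useful petals than $G$.
\item $G^1$ has at least $R-\nu-3$ useful petals.
\end{enumerate}
\end{lem}

\begin{proof}
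Write $G$ as the wedge of $\Gamma\in\A(E)$ and a rose on $\Pi$. Let $\tilde *$ be the basepoint of the universal cover $\widetilde\Gamma$, and let $w_1,\dots,w_R$ be the letters of $W$. Given points $p_1,\dots,p_R\in\widetilde\Gamma$, replace the petal $w_i$ by an edge $z_i$ from the image of $p_i$ to $*$. Mark the new graph by letting $w_i$ be the image of $[\tilde *,p_i]$ followed by $z_i$. If all $p_i=\tilde *$, this is $G$. The path $G^\lambda$ is obtained by moving the $p_i$ and changing the lengths of the $z_i$. Property (1) is then automatic.

In the case of $\theta$, fix $e\in E$ with $\theta(e)\neq0$, and move all $p_i$ together along the geodesic from $\tilde *$ to $e\tilde *$. At the end, $z_i$ is a petal representing $e^{-1}w_i$, and it is useful.

In the case of $a$, fix a nontrivial $E$-syllable $e$ of the cyclic normal form of $a$ in $E*\langle\Pi\rangle$. The immersed loop of $a$ covers the image of the axis of $e$. It avoids $W$, and so it is unaffected by moving the $p_i$. The midpoint of $[\tilde *,e\tilde *]$ lies on the axis of $e$. Let $I$ be the arc of the axis centred at this point whose length is half the systole of $\Gamma$. This arc projects isometrically to $\Gamma$.

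Move all $p_i$ together to the midpoint, and then spread them out inside $I$ until they are equally spaced along it, in order. Call the spacing $2\epsilon$. Finally, change the length of $z_i$ linearly to
\[ \max\{0,\ \epsilon-d_\Gamma(p_i,*)\}. \]
This number is positive for at most one $i$. The other edges $z_i$ join $*$ to distinct points different from $*$. They therefore form a tree, and collapsing them is a continuous operation in $\A(F)$. Of the $R-1$ arcs $[p_i,p_{i+1}]$, at most two are adjacent to the exceptional point, and at most $\nu$ contain a vertex of $\Gamma$ in their interior. All the others become petals of $G^1$ crossed by $a$. This proves (3).

In both cases, the images of the $p_i$ lie at all times in an embedded arc of $\Gamma$. Such an arc meets the interiors of at most two petals. Every other useful petal of $G$ remains a loop at $*$ and remains useful. This proves (2).
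\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:useful}]
We apply the local move over the members of a cover, in an order that keeps the spare petals for later moves intact.

\smallskip
\emph{Step 1: a family with locally constant petals.}
Apply Lemma~\ref{lem:realize} to the sets $M_V$. This gives the sets $Q_V$ and a first family of graphs. Choose a cover that is fine for this family, with each member contained in some $Q_V$. Label each member by all petals of the graph over one of its points, and apply Lemma~\ref{lem:realize} again. We obtain a family $G_x\in\A_k(F)$ and an open cover $\mathcal W$ with the following property. Each member of $\mathcal W$ lies in some $Q_V$, and the graphs over it have $n-3k$ petals in common, including $M_V$.

\smallskip
\emph{Step 2: reserving petals.}
Apply Lemma~\ref{lem:cover} to $\mathcal W$ with $m=L$, obtaining a thin cover $\{D\}$. For each $D$ there are a member $V(D)$ and a set $\Sigma_D\supset M_{V(D)}$ of $n-3k$ petals such that
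\[ x\in Q_{V(D)}\quad\text{and}\quad\Sigma_D\subset\Pet(G_x) \]
whenever $x$ lies in a member within $L$ steps of $D$.

Colour the cover with $1,\dots,L$ so that distinct members of the same colour are disjoint. Define inductively
\[ \nu_c=k+1+R_1+\dots+R_{c-1},\qquad R_c=r+2L+3+\nu_c . \]
For $D$ of colour $c$, choose $W_D\subset\Sigma_D$ of size $R_c$ such that either all or none of its petals are useful. We require $W_D$ to be disjoint from $M_{V(D')}$ for all $D'$ within $2L$ steps of $D$, and from $W_{D'}$ for all such $D'\neq D$. There are at most $L^{2L}$ of these $D'$. So the choices can be made one at a time, provided that
\[ n-3k\geq L^{2L}(L+1+R_L)+2R_L . \]
Let $M_V'$ be obtained from $M_V$ by deleting one petal, chosen to be useful if $M_V$ contains a useful petal.

Write $D\preceq D'$ if there is a chain $D=D_0,\dots,D_j=D'$, with $j\geq0$, in which consecutive members meet and the colours increase. Such a chain has fewer than $L$ steps. Put
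\[ \Pi_D=\bigcup_{D'\succeq D}\bigl(M'_{V(D')}\cup W_{D'}\bigr). \]
Then $\Pi_D\subset\Pet(G_x)$ for $x\in D$, and
\begin{equation}\label{eq:nested}
\Pi_{D'}\subset\Pi_D\setminus W_D\qquad\text{if $D'$ meets $D$ and has larger colour.}
\end{equation}

Call $D$ \emph{idle} if $W_{D'}$ consists of useful petals for some $D'\succeq D$. We claim that if $D$ is not idle, then $\Pi_D$ and $W_D$ satisfy the hypotheses of Lemma~\ref{lem:move}. This is clear if $\Pi_D$ has no useful petal. Otherwise some $M'_{V(D')}$ with $D'\succeq D$ contains a useful petal, so the petal deleted from $M_{V(D')}$ is useful as well. It is a petal of $G_x$ for $x\in D$. It does not belong to $\Pi_D$: it is not in any $W_{D''}$ with $D''\succeq D$, by the choice of these sets, and it is not in any $M'_{V(D'')}$, since $V(D')$ and $V(D'')$ meet. So $G_x$ has a useful petal outside $\Pi_D$, which proves the claim.

\smallskip
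\emph{Step 3: modifying the family.}
Choose continuous functions $\lambda_D:\R^k\to[0,1]$, compactly supported in $D$, such that the sets $\{\lambda_D=1\}$ cover $\R^k$. We treat the colours $c=1,\dots,L$ in turn. For every non-idle $D$ of colour $c$ and every $x\in D$, replace $G_x$ by the graph $G_x^{\lambda_D(x)}$ of Lemma~\ref{lem:move}. By \eqref{eq:nested} and Lemma~\ref{lem:move}(1), the petals of $\Pi_D$ are still present over $D$ when its turn comes. So the procedure is well defined and yields a continuous family. When colour $c$ is reached, all graphs have at most $\nu_c$ vertices.

Fix $x$, and choose $D$ with $\lambda_D(x)=1$. Just after the colour of $D$ has been treated, $G_x$ has at least $r+2L$ useful petals. If $D$ is not idle, this is Lemma~\ref{lem:move}(3). If $D$ is idle, it holds because $\Pi_D$ contains a set $W_{D'}$ of useful petals. Each later colour costs at most two useful petals, which proves (1).

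For (2), let $D$ be the member of largest colour containing $x$. The final graph $G_x$ has all petals of $\Pi_D\setminus W_D$. These include the $L$ petals of $M'_{V(D)}$, and $x\in Q_{V(D)}$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:higher}}\label{sec:proof}

Assume that $k=1$ and $n\geq3$, or that $n$ is large in terms of $k$. We use twist lines in the first case and petal systems in the second.

\begin{prop}\label{prop:push}
For every continuous map $g:\R^k\to CV_n$ there is a continuous map $f:\R^k\to\partial FF_n$ that takes no value of surface type and satisfies
\[ (f(x)\,|\,\pi g(x))\geq d(o,\pi g(x))-C\qquad\text{for all }x. \]
\end{prop}

\begin{proof}
By Proposition~\ref{prop:limit} and Theorems~\ref{thm:lines} and~\ref{thm:petals}, it suffices to find a system in the relevant class with $d(b(x),\pi g(x))\leq C$.

Choose basepoints continuously as in Section~\ref{sec:prelim}, and collapse separating edges. This turns $g$ into a map to $\A(F)$ and changes $\pi g$ by a bounded amount. The graphs that collapse onto a given marked rose form an open set, and these sets cover $\A(F)$. Triangulate $\R^k$ so finely that all graphs over the closed star of each vertex $v$ collapse onto one rose $R_v$. Up to the action of $\mathrm{Aut}(F)$, there are finitely many possibilities for the pair $R_v,R_{v'}$ when $v,v'$ are adjacent.

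For twist lines, write the consecutive roses as $R\psi_m$, with $R$ fixed. The elements $\psi_{m+1}\psi_m^{-1}$ then lie in a finite set that depends only on $n$. Fix a twist $\rho$. For each $\psi$ in this finite set, Proposition~\ref{prop:connected} gives an edge path of positive length from $\rho$ to $\rho\cdot\psi$. Translates of these finitely many paths join the vertices $\rho\cdot\psi_m$, and they form the required twist line.

For petal systems, consider the spine of $\A_k(F)$. It is a locally finite, $(k-1)$-connected complex with a cocompact action of $\mathrm{Aut}(F)$. Hence a sphere of dimension less than $k$ and of bounded diameter bounds a disc of bounded diameter in it. So $v\mapsto R_v$ extends over the skeleta to a family $G_x\in\A_k(F)$ with $d(\pi G_x,\pi g(x))\leq C$. Choose a cover that is fine for $G$, with points $x_V\in V$. Since $n-3k\geq L(L+1)$, we can choose sets $M_V\subset\Pet(G_{x_V})$ of size $L+1$ that are disjoint for distinct members that meet. This is the required petal system.
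\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:higher}]
Let $h:S^{k-1}\to\partial FF_n$ be continuous and nonconstant, and put
\[ r=\inf\{(h(y)|h(y')):y,y'\in S^{k-1}\}. \]
Take a locally finite triangulation of the open unit disc whose simplices have diameter tending to zero near the boundary. For each vertex $v$, choose a nearest point $\bar v\in S^{k-1}$ and a rose $g(v)\in CV_n$ with
\[ (\pi g(v)\,|\,h(\bar v))\geq r+|v-\bar v|^{-1}. \]
This is possible because the projections of roses are coarsely dense in $FF_n$. Extend $g$ over the skeleta, using Lemma~\ref{lem:cone} to contract the image of the boundary of each simplex to the image of one of its vertices.

If $z$ lies on a geodesic from $z_1$ to $z_2$, then $(z|\xi)\geq\min_i(z_i|\xi)-C$ for every $\xi$. Apply this at most $k$ times. For $x$ in a simplex $\sigma$ and $y\in S^{k-1}$, we get
\[ (\pi g(x)\,|\,h(y))\geq\min_{v\in\sigma}\ \min\bigl\{r+|v-\bar v|^{-1},\ (h(\bar v)|h(y))\bigr\}-C, \]
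where $v$ ranges over the vertices of $\sigma$. The right side is always at least $r-C$, and it tends to infinity as $x\to y$.

Identify the open disc with $\R^k$, and let $f$ be given by Proposition~\ref{prop:push}. Since $d(o,\pi g(x))\geq(\pi g(x)|h(y))$, hyperbolicity gives
\[ (f(x)\,|\,h(y))\geq(\pi g(x)\,|\,h(y))-C. \]
Hence $f(x)\to h(y)$ as $x\to y$, so $f$ and $h$ together define a continuous map of the closed disc. Any two points of its image have Gromov product at least $r-C$. In a visual metric, the diameter of the image is therefore at most a constant times that of $h(S^{k-1})$. No value of $f$ is of surface type.

For $k=1$ and $n\geq3$ this is Theorem~\ref{thm:main}. Applying the argument in each dimension $j\leq k$ gives Theorem~\ref{thm:higher}. In both cases the local statements follow from the diameter bound.
\end{proof}

\section{One-endedness}\label{sec:ends}

\begin{proof}[Proof of Corollary~\ref{cor:ends}]
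The action of $\Out(F_n)$ on $FF_n$ is cobounded and has a loxodromic element \cite{BF14}. So every point lies within bounded distance of a uniform quasigeodesic ray from $o$. Fix a ball about $o$ and two points far outside it, and follow such rays from them to points $\xi,\xi'\in\partial FF_n$. By Theorem~\ref{thm:main} there is a finite chain from $\xi$ to $\xi'$ in which consecutive points have Gromov product as large as we like. Rays to consecutive points of the chain can then be joined outside the ball. Hence $FF_n$ is one-ended.

It is shown in \cite[Section~6]{BCH} that one-endedness passes from $FF_n$ to the other three complexes, through their alignment preserving maps to $FF_n$. That argument uses the bound on the rank only to know that $FF_n$ is one-ended.
\end{proof}

\begin{thebibliography}{BCH23}

\bibitem[BCH23]{BCH} M.~Bestvina, J.~Chaika and S.~Hensel. Connectivity of the Gromov boundary of the free factor complex. \emph{Ann. H. Lebesgue} 6:1291--1348, 2023. Section numbers refer to arXiv:2105.01537.

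\bibitem[BF00]{BF00} M.~Bestvina and M.~Feighn. The topology at infinity of $\Out(F_n)$. \emph{Invent. Math.} 140:651--692, 2000.

\bibitem[BF14]{BF14} M.~Bestvina and M.~Feighn. Hyperbolicity of the complex of free factors. \emph{Adv. Math.} 256:104--155, 2014.

\bibitem[BM91]{BM} M.~Bestvina and G.~Mess. The boundary of negatively curved groups. \emph{J. Amer. Math. Soc.} 4:469--481, 1991.

\bibitem[BR15]{BR} M.~Bestvina and P.~Reynolds. The boundary of the complex of free factors. \emph{Duke Math. J.} 164:2213--2251, 2015.

\bibitem[CH]{CH} J.~Chaika and S.~Hensel. Path-connectivity of the set of uniquely ergodic and cobounded foliations. Preprint, 2019.

\bibitem[CL95]{CL} M.~Cohen and M.~Lustig. Very small group actions on $\R$-trees and Dehn twist automorphisms. \emph{Topology} 34:575--617, 1995.

\bibitem[CM87]{CM} M.~Culler and J.~Morgan. Group actions on $\R$-trees. \emph{Proc. London Math. Soc.} 55:571--604, 1987.

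\bibitem[FM11]{FM} S.~Francaviglia and A.~Martino. Metric properties of Outer space. \emph{Publ. Mat.} 55:433--473, 2011.

\bibitem[Gab09]{Gab09} D.~Gabai. Almost filling laminations and the connectivity of ending lamination space. \emph{Geom. Topol.} 13:1017--1041, 2009.

\bibitem[Gab14]{Gab14} D.~Gabai. On the topology of ending lamination space. \emph{Geom. Topol.} 18:2683--2745, 2014.

\bibitem[GL07]{GL} V.~Guirardel and G.~Levitt. The outer space of a free product. \emph{Proc. London Math. Soc.} 94:695--714, 2007.

\bibitem[Ham]{Ham} U.~Hamenst\"adt. The boundary of the free splitting graph and the free factor graph. arXiv:1211.1630.

\bibitem[HV98]{HV} A.~Hatcher and K.~Vogtmann. Cerf theory for graphs. \emph{J. London Math. Soc.} 58:633--655, 1998.

\bibitem[Kla]{Kla} E.~Klarreich. The boundary at infinity of the curve complex and the relative Teichm\"uller space. arXiv:1803.10339.

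\bibitem[LL03]{LL} G.~Levitt and M.~Lustig. Irreducible automorphisms of $F_n$ have north-south dynamics on compactified outer space. \emph{J. Inst. Math. Jussieu} 2:59--72, 2003.

\bibitem[LS09]{LS} C.~Leininger and S.~Schleimer. Connectivity of the space of ending laminations. \emph{Duke Math. J.} 150:533--575, 2009.

\bibitem[Mag35]{Mag} W.~Magnus. \"Uber $n$-dimensionale Gittertransformationen. \emph{Acta Math.} 64:353--367, 1935.

\bibitem[MR]{MR} B.~Mann and P.~Reynolds. Constructing non-uniquely ergodic arational trees. arXiv:1311.1771.

\bibitem[Mu]{Mu} Z.~Mu. Linear connectivity of boundaries of right-angled Coxeter groups. arXiv:2611.23692.

\bibitem[Pau89]{Pau} F.~Paulin. The Gromov topology on $\R$-trees. \emph{Topology Appl.} 32:197--221, 1989.

\bibitem[Put08]{Put} A.~Putman. A note on the connectivity of certain complexes associated to surfaces. \emph{Enseign. Math.} 54:287--301, 2008.

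\bibitem[Rey]{Rey} P.~Reynolds. Reducing systems for very small trees. arXiv:1211.3378.

\bibitem[Wri]{Wri} A.~Wright. Spheres in the curve graph and linear connectivity of the Gromov boundary. arXiv:2304.03004.

\end{thebibliography}
\end{document}
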